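# Local quantum field theories from factorized scattering: the O(N) sigma models and the convergence of form factor series

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove modular nuclearity at every distance for factorizing S-matrices that satisfy a bound on their time delay. This gives local, asymptotically complete quantum field theories, with observables in arbitrarily small regions, for the S-matrices of the O(N) sigma models (all N ≥ 3), the sinh-Gordon model and the repulsive sine-Gordon model. We also prove that the two-point form factor series converges at all distances, for every solution of Smirnov's axioms with power growth, in the SU(2)-invariant Thirring and repulsive sine-Gordon models. Both proofs rest on a Jensen inequality for vector-valued functions glued by an S-matrix.

## 1. Introduction and results

Smirnov [S] introduced the level-zero qKZ equation as the equation for form factors of the SU(2)-invariant Thirring model. Tarasov [T] proved that hypergeometric integrals give all its solutions. That result concerns a fixed particle number $n$. The purpose of the programme is to construct a local quantum field theory from its S-matrix, and this requires estimates that can be summed over $n$. The problem has been studied in two forms.

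**Form factor series.** For nonconstant S-matrices, the best result is Kozlowski's proof of convergence for spacelike two-point functions of exponential fields in the sinh-Gordon model [K]. The Wightman axioms for that model are known conditionally on a convergence conjecture [KS1]. Explicit form factors are available for non-diagonal scattering [KiS, S, KS2], but to my knowledge convergence was open.

**Local algebras.** Buchholz and Lechner [BL] reduced the existence of local observables to the modular nuclearity condition of [BDL].

- Lechner [L2] proved this condition for scalar S-matrices with $S(0)=-1$ above a minimal distance. The original claim for all distances was later corrected; see [AL, BC] for the resulting status.
- Alazzawi and Lechner [AL] treated diagonal S-matrices, also above a minimal distance. Their result for the O(N) sigma models depends on a conjectural intertwiner.
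- Arbitrarily small regions were accessible for certain constant S-matrices, such as the Ising and Federbush-type models [L1, Ta].

Recent preprints construct Euclidean continuum limits of the lattice O(3) model [O] and of the marginal sine-Gordon model [Bh]. Their stated results do not include the S-matrix or asymptotic completeness.

### Setting

We follow [LS, AL], with one mass $m>0$. Let $V$ be a finite-dimensional Hilbert space with orthonormal basis $e_\alpha$ and antiunitary involution $Je_\alpha=e_{\bar\alpha}$. Let $P$ be the flip on $V\otimes V$. A subscript $k$ means action on the tensor factors $k,k+1$.

A *regular S-matrix* is a bounded holomorphic $\operatorname{End}(V\otimes V)$-valued function on a strip $-\kappa<\operatorname{Im}\theta<\pi+\kappa$, with $0<\kappa<\pi/2$, such that for real arguments

$$S(\theta)^*=S(\theta)^{-1}=S(-\theta)=(J\otimes J)PS(\theta)P(J\otimes J),$$
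$$S(\theta)_1S(\theta+\theta')_2S(\theta')_1=S(\theta')_2S(\theta+\theta')_1S(\theta)_2,$$
$$\langle Ju_1\otimes u_2,S(i\pi-\theta)\,v_1\otimes Jv_2\rangle=\langle u_2\otimes v_2,S(\theta)\,u_1\otimes v_1\rangle .$$

It is also required to commute with the global symmetry group, if one is given.

The Hilbert space is $\mathcal H=\bigoplus_n\mathcal H_n$, with vacuum $\Omega$. Here $\mathcal H_n\subset L^2(\mathbb R^n;V^{\otimes n})$ is defined by the exchange relations

$$\psi(\dots,\theta_k,\theta_{k+1},\dots)=S(\theta_{k+1}-\theta_k)_k\,\psi(\dots,\theta_{k+1},\theta_k,\dots).\tag{1}$$

It carries a Poincaré representation $U$ and a von Neumann algebra $\mathcal M$, recalled in §4, attached to the wedge $W=\{x^1>|x^0|\}$. Let $\Delta$ be the modular operator of $(\mathcal M,\Omega)$. To a double cone $O=(W+x)\cap(-W+y)$ one assigns

$$\mathcal F(O)=U(x)\mathcal MU(x)^*\cap U(y)\mathcal M'U(y)^*.$$

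This net is local and covariant and has positive energy. The problem is to show that it contains more than multiples of the identity.

### The hypothesis

Let $D(\theta)=-iS(\theta)^{-1}S'(\theta)$ be the time delay matrix, which is selfadjoint for real $\theta$. Write $\hat K(k)=\int K(x)e^{-ikx}dx$.

**(D)** $S(0)=-1$, and $D(\theta)\le2\pi K(\theta)$ for a real, even, bounded, integrable function $K$ with $1-\hat K(k)\ge c\min(k^2,1)$ for some $c>0$.

**(D+)** Condition (D) holds with $0\le K(\theta)\le C/(1+\theta^2)$ and $\int K<1$.

**Proposition 1.** *The S-matrices of the O(N) sigma models, $N\ge3$, and of the sinh-Gordon model satisfy (D). Those of the sine-Gordon model with $4\pi<\beta^2\le8\pi$ and of the SU(2)-invariant Thirring model satisfy (D+).*

Put $\ell(s)=3+|\log(ms)|$.

**Theorem A.** *Let $S$ be a regular S-matrix satisfying (D). For every $s>0$ the map*

$$\Xi(s):\mathcal M\to\mathcal H,\qquad A\mapsto\Delta^{1/4}U((0,s))A\Omega$$

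*is nuclear, and $\log\|\Xi(s)\|_1\le C\,\ell(s)^3\log^2\ell(s)$. Consequently:*

1. *For every double cone $O$, the algebra $\mathcal F(O)$ is the hyperfinite type $\mathrm{III}_1$ factor, and $\Omega$ is cyclic and separating for it.*
2. *The theory is asymptotically complete, and its scattering operator is the factorizing one with two-particle S-matrix $S$.*

*This applies to the O(N) sigma models for all $N\ge3$, to sinh-Gordon at every coupling, and to sine-Gordon for $4\pi<\beta^2\le8\pi$.*

### Form factors

A *form factor sequence* is a sequence of continuous functions $F_n:\mathbb R^n\to V^{\otimes n}$, $n\ge0$, with the following properties. For distinct real $\theta_1,\dots,\theta_{n-1}$, write $g(z)=F_n(\theta_1,\dots,\theta_{n-1},z)$.

- **(F1)** $F_n$ satisfies (1).
- **(F2)** $g$ is meromorphic near the strip $0\le\operatorname{Im}z\le2\pi$. For real $x$, $g(x+2\pi i)=U_nF_n(x,\theta_1,\dots,\theta_{n-1})$ with a constant unitary $U_n$.
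- **(F3)** The singularities of $g$ in this strip are at most simple poles at $\theta_j+i\pi$. The residue there has norm at most $C_0\|F_{n-2}(\theta_1,\dots,\widehat{\theta_j},\dots,\theta_{n-1})\|$.
- **(F4)** $\|F_n(\theta)\|\le C_ne^{C_n|\theta|_\infty}$ on $\mathbb R^n$, and $g(z)=O(e^{d|\operatorname{Re}z|})$ at infinity in the strip.

Only $C_0$ and $d$ must be independent of $n$. The constants $C_n$ are arbitrary, and the implied constant in (F4) may depend on $n$ and the $\theta_j$.

Smirnov's axioms imply (F1)–(F3), with $U_n$ a cyclic shift times any unitary twist. Condition (F4) is the usual requirement of power growth in the momenta. For the SU(2) Thirring model, (F1) and (F2) give the level-zero qKZ equation of [T], after a scalar factor is removed.

**Theorem B.** *Let $S$ be smooth and unitary on $\mathbb R$ and satisfy (D+). For every form factor sequence there is a constant $C$ such that*

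$$\|F_n(\theta)\|\le C\exp\Big(-n^{4/3}+\sum_j\theta_j^2\Big)\qquad(n\ge0,\ \theta\in\mathbb R^n).\tag{2}$$

*Hence the two-point series*

$$\mathcal W(r)=\sum_n\frac1{n!\,(2\pi)^n}\int\|F_n(\theta)\|^2e^{-mr\sum_j\cosh\theta_j}\,d\theta$$

*converges for every $r>0$, and $\mathcal W(r)\le e^{C\ell(r)^8}$.*

The spectral weight below energy $E$ is at most $e\,\mathcal W(1/E)$. So the Minkowski two-point series also converges absolutely against every test function whose Fourier transform is $O(e^{-|p|^\epsilon})$. For $0<\epsilon<1$, such functions exist with arbitrarily small support. Mixed two-point functions are covered by the Cauchy–Schwarz inequality.

### Method

For a continuous solution of (1), the norm $\|\psi\|$ is a symmetric function. Since $S(0)=-1$, the solution vanishes whenever two rapidities coincide. We call these the *Pauli zeros*.

In Jensen's formula each Pauli zero contributes a unit charge, and the S-matrix screens this charge by at most $K$. Condition (D) makes the remaining interaction positive definite. The resulting gain is almost $e^{-cn^2}$, so we can afford losses of size $n^{Cn}$ elsewhere.

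Tube analyticity and the use of the Pauli principle for nuclearity come from [L2, AL]. Logarithmic energy bounds were applied to explicit scalar form factors in [K]. The new step, Lemma 2, obtains such an energy from the exchange relations alone.

Below, $C,c>0$ may change from line to line. They depend only on $S$, and in §6 also on the given sequence $(F_n)$.

## 2. The examples: proof of Proposition 1

The algebraic properties of the following S-matrices are classical [ZZ]. In each case $S(0)=-1$, and $S(\theta)$ is diagonal in a basis independent of $\theta$. The eigenvalues of $D$ are therefore the *delays* $-i(\log s)'$ of the eigenvalues $s$ of $S$. For $b>0$, the factor $(\theta+ib)/(\theta-ib)$ has negative delay $-2b/(\theta^2+b^2)$.

**Sinh-Gordon.** Here $S=(\sinh\theta-ia)/(\sinh\theta+ia)$ with $0<a\le1$. Take

$$K=\frac D{2\pi}=\frac{a\cosh\theta}{\pi(\sinh^2\theta+a^2)}.$$

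This is a positive probability density, so $1-\hat K(k)=\int K(x)(1-\cos kx)\,dx\ge c\min(k^2,1)$.

**O(N).** Put $a=1/(N-2)$ and $x=\theta/2\pi i$. The eigenvalues on traceless symmetric, antisymmetric and invariant tensors are

$$s_+=-\frac{\Gamma(a+x)\Gamma(\frac12+x)\Gamma(\frac12+a-x)\Gamma(1-x)}{\Gamma(a-x)\Gamma(\frac12-x)\Gamma(\frac12+a+x)\Gamma(1+x)},$$
$$s_-=-s_+\frac{\theta+2\pi ia}{\theta-2\pi ia},\qquad s_0=-s_-\frac{\theta+i\pi}{\theta-i\pi}.$$

The zeros of $s_+$ cancel the poles of the two rational factors. Together with Stirling's formula, this gives regularity.

The largest delay is that of $s_+$. Call it $2\pi K$. The identity

$$\frac{\Gamma'}{\Gamma}\Big(u+\frac12\Big)-\frac{\Gamma'}{\Gamma}(u)=\int_0^\infty\frac{e^{-ut}\,dt}{1+e^{-t/2}}$$

gives

$$\hat K(k)=\frac{e^{-2\pi a|k|}+e^{-\pi|k|}}{1+e^{-\pi|k|}},\qquad 1-\hat K(k)=\frac{1-e^{-2\pi a|k|}}{1+e^{-\pi|k|}}.$$

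The function $K$ is bounded, and two integrations by parts show that $K=O(\theta^{-2})$. Thus (D) holds.

**Sine-Gordon.** Put $\xi=\beta^2/(8\pi-\beta^2)\in(1,\infty]$. At $\xi=\infty$ all formulas are understood as limits. On $e_\pm\otimes e_\pm$ the eigenvalue is

$$S_0=-\exp\Big(2i\int_0^\infty\hat K_0(k)\frac{\sin k\theta}k\,dk\Big),\qquad \hat K_0(k)=\frac1{2\cosh(\pi k/2)}\cdot\frac{\sinh(\pi(\xi-1)k/2)}{\sinh(\pi\xi k/2)}.$$

On $e_+\otimes e_-\pm e_-\otimes e_+$ the eigenvalues are

$$S_0\,\frac{\sinh((i\pi+\theta)/2\xi)}{\sinh((i\pi-\theta)/2\xi)},\qquad S_0\,\frac{\cosh((i\pi+\theta)/2\xi)}{\cosh((i\pi-\theta)/2\xi)}.$$

These functions are bounded and holomorphic for $-\kappa\le\operatorname{Im}\theta\le3\pi/4$ if $\kappa$ is small. Crossing then gives regularity.

Both factors of $\hat K_0$ are Fourier transforms of positive functions. So $K_0\ge0$, and also $K_0\le C/(1+\theta^2)$ and $\int K_0=(\xi-1)/2\xi$. The delay of $S_0$ is $2\pi K_0$. The two ratios have delays

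$$\mp\frac{\sin(\pi/\xi)}{\xi\,(\cosh(\theta/\xi)\mp\cos(\pi/\xi))}.$$

The first is negative. The second is nonnegative and has integral $2\pi/\xi$. Adding the second to $2\pi K_0$ gives a majorant $2\pi K$ with

$$\int K=\frac{\xi+1}{2\xi}=\frac{4\pi}{\beta^2}<1.$$

**SU(2) Thirring.** Here $S=S_0\,(\theta P-i\pi)/(\theta-i\pi)$, with $S_0$ taken at $\xi=\infty$. It is conjugate by $\sigma^3\otimes1$ to the sine-Gordon matrix at $\beta^2=8\pi$, so it satisfies (D+). ∎

## 3. Two potential-theoretic lemmas

Assume (D). Write $z=x+iy$, and let

$$\Sigma=\{|y|\le\pi/2\},\qquad G(z)=-\log|\tanh(z/2)|.$$

Then $G$ vanishes on $\partial\Sigma$, and $\nabla^2G=-2\pi\delta_0$ inside. All measures below are carried by the real axis. On that axis put

$$w=G-G*K.$$

Fix distinct real points $x_1,\dots,x_q$. Call a real function $\omega$ a *weight* if, for some $0\le\gamma<1$:

- $\omega-\gamma\sum_j\log|z-x_j|$ is continuous on $\Sigma$;
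- $\nabla^2\omega=2\pi\nu$ inside $\Sigma$, where $\nu$ is $\gamma\sum_j\delta_{x_j}$ plus a bounded density on $\mathbb R$.

**Lemma 2 (Jensen inequality across an S-matrix).** *Let $g_\pm$ be $V^{\otimes n}$-valued functions, holomorphic near $\Sigma\cap\{\pm y\ge0\}$ and vanishing at every $x_j$. Suppose $g_+=Tg_-$ on $\mathbb R$, where $T(x)$ is a product of constant unitaries and of one factor $S(x-x_j)_{k_j}$ for each $j$. Let $\omega$ be a weight, and put $h=\|g_\pm\|e^{-\omega}$ for $\pm y\ge0$. If $h$ is bounded, then for real $x\notin\{x_j\}$*

$$h(x)\le e^{-G*\sigma(x)}\int\frac{h(t+i\pi/2)+h(t-i\pi/2)}{2\pi\cosh(x-t)}\,dt,\tag{3}$$

*where*

$$\sigma=\sum_j\big(\delta_{x_j}-K(\cdot-x_j)\big)-\nu.\tag{4}$$

*Proof.* We may assume $g_\pm\not\equiv0$. The matrix $-iT^{-1}T'$ is a sum of unitary conjugates of the matrices $D(x-x_j)_{k_j}$. Therefore

$$-iT^{-1}T'\le2\pi\sum_jK(x-x_j).$$

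Put $u=\log\|g_\pm\|$ for $\pm y\ge0$. This function is subharmonic off the real axis.

Near a real point $x_0$, write $g_\pm=(z-x_0)^pf_\pm$ with $f_\pm(x_0)\ne0$. The order $p$ is the same on both sides, because $T$ is unitary. The functions $\log\|f_\pm\|$ are smooth and subharmonic near $x_0$, and they agree on the real axis. There $f_+'=T'f_-+Tf_-'$, so

$$\partial_y\log\|f_+\|-\partial_y\log\|f_-\|=\frac{\langle f_-,iT^{-1}T'f_-\rangle}{\|f_-\|^2}\ge-2\pi\sum_jK(x-x_j).$$

Since $p\ge1$ at each $x_j$, we obtain in the sense of distributions

$$\nabla^2u\ge2\pi\sum_j\big(\delta_{x_j}-K(\cdot-x_j)\big).$$

Thus $v=u-\omega+G*\sigma$ has nonnegative Laplacian. Near $x_j$ it equals $u-\log|z-x_j|$ plus a continuous function. Hence $e^v$ is continuous on $\Sigma$ and subharmonic inside.

It is also bounded, because $G*\sigma$ is bounded away from the $x_j$. On $\partial\Sigma$ it equals $h$. The Poisson inequality for $e^v$ is (3). ∎

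**Lemma 3 (Energy bound).** *Let $L\ge1$, and let $\theta_1,\dots,\theta_n$ be distinct reals with $\sum_j\theta_j^2\le nL^2$. Then*

$$\sum_{i\ne j}w(\theta_i-\theta_j)\ge cn^2L^{-3}-Cn\log(2n).$$

*Under (D+), $L^{-3}$ can be replaced by $L^{-1}$.*

*Proof.* On the real axis, $G(x)=2\sum_{p\ge1\text{ odd}}e^{-p|x|}/p$. Let $G_n$ be the sum over $p\le n$. Then

$$G_n\le G,\qquad\|G-G_n\|_1\le\frac4n,\qquad\|G_n\|_\infty\le C\log(2n),\qquad\hat G_n(k)\ge\frac4{1+k^2}.$$

Put $w_n=G_n-G_n*K$. Then $w\ge w_n-4\|K\|_\infty/n$ and $w_n(0)\le C\log(2n)$. Hence

$$\sum_{i\ne j}w(\theta_i-\theta_j)\ge\frac1{2\pi}\int\hat G_n(1-\hat K)\Big|\sum_je^{ik\theta_j}\Big|^2dk-Cn\log(2n).$$

The integrand is nonnegative. For $|k|\le1/L$ we have $\sum_j\cos k\theta_j\ge n/2$. Keep only this interval, and use $1-\hat K\ge ck^2$. Under (D+), use $1-\hat K\ge1-\int K>0$ instead. ∎

## 4. A crude bound on wedge-local wave functions

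We use the following facts from [LS] and [AL, §§2–3].

**(a)** There are Zamolodchikov–Faddeev operators $z_\alpha(\theta)$ and $z_\alpha^\dagger(\theta)$ on $\mathcal H$. They satisfy $z_\alpha(\theta)\Omega=0$, the bound $\|z^\dagger(f)|_{\mathcal H_n}\|\le\sqrt{n+1}\,\|f\|_2$, and

$$z_\alpha(\theta)z_\beta^\dagger(\theta')=\sum_{\gamma,\delta}S^{\alpha\gamma}_{\beta\delta}(\theta'-\theta)z^\dagger_\gamma(\theta')z_\delta(\theta)+\delta_{\alpha\beta}\,\delta(\theta-\theta').$$

**(b)** Put $p(\theta)=m(\cosh\theta,\sinh\theta)$ and $f^\pm(\theta)=\int f(x)e^{\pm ip(\theta)\cdot x}d^2x$. The algebra $\mathcal M$ is the commutant of the von Neumann algebra generated by the fields

$$\phi_\alpha(f)=\int\big(f^+(\theta)z^\dagger_{\bar\alpha}(\theta)+f^-(\theta)z_\alpha(\theta)\big)d\theta,\qquad\operatorname{supp}f\subset-W.$$

Its elements commute with these fields in matrix elements between vectors of finite particle number.

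**(c)** The vacuum is cyclic and separating for $\mathcal M$, and the modular group is the group of boosts. The operator $\Delta^{1/4}$ continues all rapidities simultaneously by $-i\pi/2$. The translation $U(x)$ multiplies by $e^{i\sum_jp(\theta_j)\cdot x}$.

**(d)** Suppose $\Xi(s)$ is nuclear. Then conclusion 1 of Theorem A holds for double cones of proper diameter greater than $s$ ([BL, L2]; see [AL, Theorem 3.4]). Cyclicity of $\Omega$ for a double cone algebra implies conclusion 2 [LS].

Let $A\in\mathcal M$, and let $\Psi,\Phi$ have finite particle number. From (b),

$$\int h(\theta)\langle\Psi,[z_\alpha(\theta),A]\Phi\rangle\,d\theta=\int h(\theta-i\pi)\langle\Psi,[A,z^\dagger_{\bar\alpha}(\theta)]\Phi\rangle\,d\theta\tag{5}$$

for every $h$ in the Hardy space $H^2(-\pi<\operatorname{Im}\theta<0)$. Indeed, (b) gives (5) for $h=f^-$, and both matrix elements are $L^2$ functions by (a). The functions $f^-$ form a translation-invariant subspace of $H^2$ that is dense in $L^2$. They are therefore a core for the selfadjoint operator $h\mapsto h(\cdot-i\pi)$.

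Let

$$Q=\{\lambda\in\mathbb R^n:3\pi/4\ge\lambda_1\ge\dots\ge\lambda_n\ge\pi/4\},$$

and let $Q_\eta$ be its open $\eta$-neighbourhood in the sup norm.

**Proposition 4.** *Let $S$ be regular, let $A\in\mathcal M$ with $\|A\|\le1$, and put $\eta=\kappa/6n$. Then $\psi=(A\Omega)_n$ has a holomorphic continuation to $\mathbb R^n-iQ_\eta$. It satisfies (1) whenever both arguments lie in this tube, and*

$$\|\psi(\zeta)\|\le(2n)^{Cn}\qquad\text{on }\mathbb R^n-iQ_{\eta/2}.$$

*Proof.* **Step 1: crossing.** Fix indices $\alpha_1,\dots,\alpha_n$. For $0\le k\le n$ define the tempered distribution

$$\mu_k(\theta)=\langle\Omega,z_{\alpha_n}(\theta_n)\cdots z_{\alpha_{k+1}}(\theta_{k+1})\,A\,z^\dagger_{\bar\alpha_k}(\theta_k)\cdots z^\dagger_{\bar\alpha_1}(\theta_1)\Omega\rangle.$$

Then $\mu_0=\sqrt{n!}\,\psi^{\alpha_1\dots\alpha_n}$, and $|\mu_k(f_1\otimes\dots\otimes f_n)|\le\sqrt{n!}\prod_j\|f_j\|_2$. Expand a test function in Hermite functions centred at any $a\in\mathbb R^n$. The Cauchy–Schwarz inequality gives

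$$|\mu_k(\varphi)|\le C^n\sqrt{n!}\,\Big\|\prod_j\big((\theta_j-a_j)^2-\partial_j^2\big)\varphi\Big\|_2.\tag{6}$$

For $t\in\mathbb R^n$ put

$$b(u)=\frac u{u+i/n},\qquad B(\zeta)=\prod_{j\ne l}b(\zeta_j-\zeta_l+i\pi),\qquad\varphi(\zeta)=B(\zeta)\,e^{-\sum_j(\zeta_j-a_j)^2-it\cdot\zeta}.$$

For $\operatorname{Im}u\ge0$ we have $|b^{(r)}(u)|\le r!\,n^r$ for all $r\ge0$. So $B$ is holomorphic near the polystrip $-\pi\le\operatorname{Im}\zeta_j\le0$. There Leibniz's rule gives $|\partial^\beta B|\le(8n^2)^{|\beta|}$ for $\beta\in\{0,1,2\}^n$.

Let $\varphi_k(\theta)=\varphi(\theta_1-i\pi,\dots,\theta_k-i\pi,\theta_{k+1},\dots,\theta_n)$. It vanishes when $\theta_j=\theta_l$ with $j\le k<l$. We claim that

$$\mu_{k-1}(\varphi_{k-1})=\mu_k(\varphi_k).\tag{7}$$

Apply (5) in the variable $\theta_k$, after expanding in Hermite functions in the other variables.

The left side is $\mu_{k-1}(\varphi_{k-1})$ minus a term in which $z_{\alpha_k}(\theta_k)$ stands to the right of $A$. By (a), that term is a sum of contractions containing $\delta(\theta_k-\theta_j)$ with $j<k$. These vanish on $\varphi_{k-1}$.

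Likewise, the right side is $\mu_k(\varphi_k)$ minus contractions containing $\delta(\theta_k-\theta_l)$ with $l>k$. These vanish on $\varphi_k$. This proves (7).

Put $\chi_a=B\,e^{-\sum_j(\theta_j-a_j)^2}\psi$ and $T_k=t_1+\dots+t_k$, with $T_0=0$. In $\varphi_k$, the factor $e^{-it\cdot\zeta}$ has modulus $e^{-\pi T_k}$. By (7) we may apply (6) with whichever $k$ is best. This gives, uniformly in $a$,

$$\|\hat\chi_a(t)\|\le(2n)^{Cn}\prod_j(1+t_j^2)\;e^{-\pi\max_kT_k}.\tag{8}$$

**Step 2: the open simplex.** Let $\Lambda=\{\pi>\lambda_1>\dots>\lambda_n>0\}$, and set $\lambda_0=\pi$, $\lambda_{n+1}=0$. If all gaps $\lambda_k-\lambda_{k+1}$ are at least $\delta$, then

$$\pi\max_lT_l-\lambda\cdot t=\sum_{k=0}^n(\lambda_k-\lambda_{k+1})\big(\max_lT_l-T_k\big)\ge\frac\delta2\sum_j|t_j|.$$

Fourier inversion and (8) continue $\chi_a$ to $\mathbb R^n-i\Lambda$, with the bound $(2n)^{Cn}\delta^{-3n}$.

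Since $B$ has no zeros there, this continues $\psi$. The continuation does not depend on $a$, because it is determined by its boundary value.

For $\lambda\in[\pi/8,7\pi/8]^n$ we have $|B|^{-1}\le(1+C/n)^{n^2}\le C^n$. Choosing $a=\theta$, we get for such $\lambda\in\Lambda$

$$\|\psi(\theta-i\lambda)\|\le(2n)^{Cn}\,\delta(\lambda)^{-3n},\qquad\delta(\lambda)=\min\Big(\frac\pi8,\ \min_{j\ne l}|\lambda_j-\lambda_l|\Big).\tag{9}$$

**Step 3: continuation across the walls.** The set $\mathcal C=\{\lambda:e^{\lambda\cdot t}\hat\chi_0\in L^2\}$ is convex and contains $0$ and $\Lambda$. Let

$$\mathcal N=\{\lambda\in(0,\pi)^n:|\lambda_j-\lambda_l|<\kappa\text{ for all }j,l\}.$$

Take $\lambda\in\mathcal N$ with distinct entries, and a permutation $\tau$ with $\lambda_\tau\in\Lambda$. Since $B$ is symmetric, $\chi_0$ satisfies (1). So $\chi_0(\theta)=S^\tau(\theta)\chi_0(\theta_\tau)$, where $S^\tau$ is a product of factors $S(\theta_j-\theta_l)$.

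After the substitution $\theta\mapsto\theta-iu\lambda$, the right side is a bounded continuous $L^2$-valued function on $0\le\operatorname{Re}u\le1$, holomorphic inside. By the Paley–Wiener theorem, $\lambda\in\mathcal C$.

By convexity, $\mathcal C$ contains the open set $\mathcal U=\operatorname{conv}(\Lambda\cup\mathcal N)\subset(0,\pi)^n$. Hence $\chi_0$ and $\psi$ are holomorphic on $\mathbb R^n-i\mathcal U$.

Relation (1) holds over $\mathcal N$, since its two sides have the same boundary value. Let $\tau_k$ exchange the entries $k$ and $k+1$. By the identity theorem, (1) then holds over the convex set $\mathcal U\cap\tau_k\mathcal U\cap\{|\lambda_k-\lambda_{k+1}|<\kappa\}$.

Finally, $Q_\eta\subset\mathcal U$. To see this, let $o=(\pi/2,\dots,\pi/2)$, $\lambda\in Q$ and $|v|_\infty<\eta$. Then

$$\lambda+v=\tfrac23\big(o+\tfrac32(\lambda-o)\big)+\tfrac13(o+3v)\in\tfrac23\overline\Lambda+\tfrac13\mathcal N\subset\mathcal U.$$

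**Step 4: the bound on the walls.** If $\lambda\in Q_\eta$ and $\lambda_k<\lambda_{k+1}$, then $\lambda_{k+1}-\lambda_k<2\eta$ and $\tau_k\lambda\in Q_\eta$. By unitarity and Cauchy's estimate for $S'$, the corresponding exchange matrix has norm at most $1+C\eta$.

Sorting $\lambda$ therefore costs at most $(1+C\eta)^{n^2}\le C^n$. So (9) holds for every $\lambda\in Q_\eta$ with distinct entries.

Now let $\zeta\in\mathbb R^n-iQ_{\eta/2}$. Consider the disc

$$\zeta+u\,(1,2,\dots,n),\qquad|u|\le r=\eta/2n.$$

It lies in $\mathbb R^n-iQ_\eta$. On it, each $\lambda_j-\lambda_l$ with $j\ne l$ is an affine function of $\operatorname{Im}u$ with slope of modulus at least one.

Hence the area mean of $\delta^{-1/2}$ is at most $Cn^2r^{-1/2}$. By concavity of the logarithm, the mean of $\log(1/\delta)$ is at most $C\log(2n)$. The sub-mean inequality for $\log\|\psi\|$ and (9) give $\log\|\psi(\zeta)\|\le Cn\log(2n)$. ∎

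## 5. Proof of Theorem A

Let $\|A\|\le1$ and $n\ge1$. Put $f(\zeta)=\psi(\zeta_1-i\pi/2,\dots,\zeta_n-i\pi/2)$. By (c), the $n$-particle part of $\Xi(s)$ is

$$(\Xi_n(s)A)(\theta)=e^{-ms\sum_j\cosh\theta_j}f(\theta).$$

**Step 1: improving the crude bound.** Take $\theta\in\mathbb R^n$ whose differences $\theta_i-\theta_j$, $i\ne j$, are all distinct. Split $\{1,\dots,n\}$ into a set $I$ and its complement $I'$. Define

$$g_+(z)=f(\theta_I-z/2,\ \theta_{I'}+z/2),\qquad g_-(z)=f(\theta_{I'}+z/2,\ \theta_I-z/2),$$

where each shift applies to the whole block.

On the respective halves of $\Sigma$, the imaginary parts of the arguments are nondecreasing and lie in $[-\pi/4,\pi/4]$. By Proposition 4, $g_\pm$ are holomorphic near these halves and bounded on them by $(2n)^{Cn}$.

For real $z=x$, move one block through the other using (1). This gives $g_+=Tg_-$, with one factor $S(x-(\theta_i-\theta_j))$ for each $(i,j)\in I\times I'$. At $x=\theta_i-\theta_j$ there is a Pauli zero. Lemma 2, with $\omega=0$ and $x=0$, yields

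$$\log\|f(\theta)\|\le Cn\log(2n)-\sum_{i\in I,\ j\in I'}w(\theta_i-\theta_j).$$

Average over all subsets $I$. The last sum becomes $\frac14\sum_{i\ne j}w(\theta_i-\theta_j)$. By Lemma 3 and continuity,

$$\|f(\theta)\|\le(2n)^{Cn}\exp\Big(-\frac{cn^2}{(1+|\theta|_\infty)^3}\Big)\qquad\text{for all }\theta\in\mathbb R^n.\tag{10}$$

Proposition 4 and Cauchy's estimate on polydiscs of radius $\eta/4$ also give

$$\|\partial^\beta f(\theta)\|\le(2n)^{Cn},\qquad\beta\in\{0,\dots,4\}^n.\tag{11}$$

**Step 2: a nuclear decomposition.** Fix $\chi\in C_c^\infty(-1,1)$ equal to $1$ on $[-\frac12,\frac12]$. For $a,k\in\mathbb Z^n$ and a tensor index $\alpha$, define a linear functional on $\mathcal M$ by

$$c_{a,k,\alpha}(A)=2^{-n}\int f^\alpha(\theta)\prod_j\chi(\theta_j-a_j)\,e^{-i\pi k\cdot\theta}d\theta.$$

Estimate it once by (10), and once by integration by parts and (11). The geometric mean of the two estimates is

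$$\|c_{a,k,\alpha}\|\le(2n)^{Cn}\,e^{-cn^2/(2+|a|_\infty)^3}\prod_j(1+k_j^2)^{-1}.$$

Fourier expansion on each cube gives $\Xi_n(s)A=\sum c_{a,k,\alpha}(A)\,v_{a,k,\alpha}$. Here $v_{a,k,\alpha}$ is the orthogonal projection to $\mathcal H_n$ of

$$\mathbf 1_{a+[-1/2,1/2)^n}(\theta)\;e^{i\pi k\cdot\theta}\,e^{-ms\sum_j\cosh\theta_j}\,e_\alpha .$$

With $\epsilon=ms/8$, its norm is at most $\prod_j\exp(-2\epsilon e^{|a_j|})$. Summing over $k$, $\alpha$ and $a$, we obtain

$$\|\Xi_n(s)\|_1\le(2n)^{Cn}\Big(\sum_{a\in\mathbb Z}e^{-\epsilon e^{|a|}}\Big)^n\ \sup_{R\ge0}\exp\Big(-\frac{cn^2}{(2+R)^3}-\epsilon e^R\Big).$$

Write $\ell=\ell(s)$. The sum over $a$ is at most $C\ell$. If $R\ge\ell+2\log n$, then $\epsilon e^R\ge n^2$. Therefore

$$\|\Xi_n(s)\|_1\le\exp\Big(Cn\log(n\ell)-\frac{cn^2}{(\ell+\log n)^3}\Big).$$

For $n\ge C'\ell^3\log\ell$, with $C'$ large, the right side is at most $e^{-n}$. The remaining terms, including $\|\Xi_0(s)\|_1=1$, sum to at most $\exp(C\ell^3\log^2\ell)$.

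So $\Xi(s)=\sum_n\Xi_n(s)$ is nuclear for every $s>0$, with the stated bound. Conclusions 1 and 2 follow from (d), and the examples from §2. ∎

## 6. Proof of Theorem B

There is now no bounded operator to supply a crude bound. We first derive one from the axioms, and then improve it at a maximizing configuration. Both steps use the next lemma.

Fix distinct reals $\theta_1,\dots,\theta_{n-1}$, and let $g$ be as in (F2). Put

$$\varrho(x)=\sum_{j<n}\frac1{1+(x-\theta_j)^2}.$$

We have $\varrho(x-t)\le2(1+t^2)\varrho(x)$. So convolution with a fixed positive integrable kernel of finite second moment changes $\varrho$ by at most a constant factor, in either direction.

**Lemma 5.** *Let $\omega$ be $2\pi i$-periodic and harmonic for $0<y<2\pi$, and let its restriction to $\Sigma$ be a weight for the points $x_j=\theta_j$. Suppose that $h=\|g\|e^{-\omega}$ tends to $0$ at infinity in the strip $0\le y\le2\pi$. Put*

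$$M=\max_{\mathbb R}h,\qquad R=\max_j\,e^{-\omega(\theta_j+i\pi)}\big\|\operatorname{Res}_{\theta_j+i\pi}g\big\|.$$

*If $h(x)=M>0$ at a real point $x$, then, with $\sigma$ as in (4) and an absolute constant $C$,*

$$e^{G*\sigma(x)}M\le M+CR\,\varrho(x).\tag{12}$$

*Proof.* In the open strip write $\omega=\operatorname{Re}\Theta$ with $\Theta$ holomorphic, and put $H=ge^{-\Theta}$. The norm $\|H\|=h$ extends continuously to the boundary, because of the Pauli zeros and $\gamma<1$. By (F1) and (F2), it has the same values on both boundary lines.

Let $r_j$ be the residue of $H$ at $\theta_j+i\pi$, and put

$$\Pi(z)=\sum_jr_j\,\frac{e^{-(z-\theta_j-i\pi)^2}}{z-\theta_j-i\pi}.$$

In the part of the strip where $|y-\pi|\ge\pi/2$, we have $\|\Pi(z)\|\le CR\,\varrho(\operatorname{Re}z)$.

The function $H-\Pi$ is bounded and holomorphic in the open strip. Its norm at the boundary is at most $M+CR\varrho$. The Poisson inequality therefore gives

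$$h\le M+CR\varrho\qquad\text{on the lines }y=\pi/2\text{ and }y=3\pi/2.$$

Now put $g_+(z)=g(z)$ and $g_-(z)=g(z+2\pi i)$. By (F1) and (F2), they are related on $\mathbb R$ by the product of the factors $S(x-\theta_j)$ and $U_n^{-1}$. They vanish at each $\theta_j$. Lemma 2 gives (12). ∎

**Step 1: a crude bound.** Let $N_n(L)=\max_{|\theta|_\infty\le L}\|F_n(\theta)\|$. We claim that

$$\log N_n(L)\le Cn^2\log(2+L)+CnL\qquad(n\ge1).\tag{13}$$

Choose $\epsilon>0$ so that $K_1=K+\epsilon/(1+x^2)$ has integral less than $1$. There is $n_0$ such that for $n\ge n_0$

$$\gamma=\int K_1+\frac{2(d+1)}{n-1}<1.$$

With $E(z)=\log|2\sinh(z/2)|$, define

$$\omega_0(z)=\gamma E(z)-\int K_1(t)\Big(E(z-t)-\frac{|t|}2\Big)dt,\qquad\omega(z)=\sum_{j<n}\omega_0(z-\theta_j).$$

This is a periodic weight, harmonic for $0<y<2\pi$. For it, $\sigma=(1-\gamma)\sum_j\delta_{\theta_j}+\epsilon\varrho$. Hence $G*\sigma\ge c\varrho$.

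Write $E=|x|/2+E_0$. Then $E_0\le\log2$ everywhere, and $E_0\ge0$ on $y=\pi$. Also $E_0\to0$ as $|x|\to\infty$, and $\sup_y\int|E_0(x+iy)|\,dx<\infty$. Since $K_1$ is even,

$$\omega_0(z)=\frac{d+1}{n-1}|x|+\frac12\int K_1(t)\min(|x|,|t|)\,dt+\gamma E_0(z)+O(1),$$

uniformly in $n$ and $z$. By (D+), the integral lies between $0$ and $C\log(2+|x|)$. We conclude that:

- $\omega-(d+1)|x|$ is bounded below at infinity, so $h\to0$ by (F4);
- $\omega\ge-Cn$ on the line $y=\pi$;
- $\omega(x)\le CL+Cn\log(2+L)$ when $x$ and all $\theta_j$ lie in $[-L,L]$.

If $M>0$, then (12) gives $c\varrho M\le(e^{c\varrho}-1)M\le CR\varrho$ at a maximum point. So $M\le CR$ in all cases.

If all $|\theta_j|\le L$, then (F3) gives $R\le C^nN_{n-2}(L)$. Since $\|g(x)\|\le Me^{\omega(x)}$, continuity of $F_n$ yields

$$N_n(L)\le(2+L)^{Cn}e^{CL}N_{n-2}(L)\qquad(n\ge n_0).$$

Iterating, and using (F4) for the finitely many $n<n_0$, proves (13).

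**Step 2: a maximizing configuration.** Let

$$M_n=\max_{\theta\in\mathbb R^n}\|F_n(\theta)\|\,e^{-\sum_j\theta_j^2}.$$

The maximum exists by (F4). Suppose that $n$ is large and $M_n\ge e^{-n^2}$. Let $\theta$ be a maximizer. Its entries are distinct, because of the Pauli zeros.

Put $\rho^2=\sum_j\theta_j^2$. By (13),

$$\rho^2\le n^2+Cn^2\log(2+\rho)+Cn\rho,$$

so $\rho^2\le Cn^2\log n$. Apply Lemma 3 under (D+), with $L^2=Cn\log n$. For large $n$ it gives

$$\sum_{i\ne j}w(\theta_i-\theta_j)\ge\frac{cn^{3/2}}{\sqrt{\log n}}-Cn\log(2n)\ge n^{7/5}.$$

Since $\|F_n\|$ is symmetric, we may relabel the entries so that

$$\sum_{j<n}w(\theta_n-\theta_j)\ge n^{2/5}.$$

Apply Lemma 5 with the periodic extension of $\omega=x^2+y(2\pi-y)$ from $0\le y\le2\pi$. Here $\nu=2\,dx$. Since $\int G=\pi^2/2$, we have $G*\sigma(\theta_n)\ge n^{2/5}-\pi^2$.

Put $Z=\exp\sum_{j<n}\theta_j^2$. The maximum of $h$ on $\mathbb R$ is $ZM_n$, and it is attained at $\theta_n$. By (F3) and $\omega\ge0$, we have $R\le C_0ZM_{n-2}$. Also $\varrho\le n$. Thus (12) gives

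$$e^{n^{2/5}-\pi^2}M_n\le M_n+CnM_{n-2}.$$

We have shown that for all large $n$

$$M_n\le\max\big(e^{-n^2},\ Cn\,e^{-n^{2/5}}M_{n-2}\big).$$

Since $n^{4/3}-(n-2)^{4/3}\le3n^{1/3}$, the numbers $a_n=e^{n^{4/3}}M_n$ satisfy $a_n\le\max(1,a_{n-2})$ for large $n$. They are therefore bounded, which is (2).

Finally, $\int e^{2\theta^2-mr\cosh\theta}d\theta\le e^{C\ell(r)^2}$. Hence

$$\mathcal W(r)\le C\sum_ne^{-2n^{4/3}+Cn\ell(r)^2}\le e^{C\ell(r)^8}.\qquad∎$$

## 7. What is not proved

Theorem A constructs the theories as nets of local algebras with prescribed scattering. It does not identify them with lattice continuum limits, and it does not construct their pointlike fields. Theorem B treats two-point functions; it gives neither temperedness nor convergence of the higher Wightman functions. S-matrices with bound state poles are outside the scope of this paper.
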